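\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=24mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\PP{\mathcal P}
\def\ve{\varepsilon}
\def\bs{\boldsymbol\sigma}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\ }

\begin{document}
\title{The defects of minimizers in Ericksen's model for nematic liquid crystals: hedgehogs, and lines that never cross}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the defects of minimizers of Ericksen's energy
\[
E_\ve(u)=\int_\Omega\Big(|\nabla u|^2+\big(\tfrac1{\ve^2}-1\big)|\nabla|u||^2\Big),\qquad\Omega\subset\R^3 .
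\]
For maps into $\R^3$ and $\ve^2\le3/8$ we prove that every nonconstant minimizer in the whole space is a radial hedgehog. No growth assumption is made. This is the analogue of the theorems of Brezis--Coron--Lieb and Almgren--Lieb on harmonic maps, and it is false for $\ve$ close to $1$. For maps into $\R^3/\{\pm1\}$ and small $\ve$ we prove that the only further minimizer is the straight disclination of strength one half. Consequently the crossings allowed by the structure theorem of Alper, Hardt and Lin do not occur: in every domain and for all boundary data, the defect set is a disjoint union of isolated points and embedded curves.
\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^3$ be a domain and let $\ve\in(0,1)$. Writing $\rho=|u|$ and $n=u/|u|$, we consider the energy
\begin{equation}\label{eq:E}
E_\ve(u)=\int_\Omega\Big(|\nabla u|^2+\big(\tfrac1{\ve^2}-1\big)|\nabla|u||^2\Big)
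=\int_\Omega\Big(\frac{|\nabla\rho|^2}{\ve^2}+\rho^2|\nabla n|^2\Big).
\end{equation}
It makes sense for \emph{vector fields} $u:\Omega\to\R^3$ and for \emph{line fields} $u:\Omega\to\PP:=\R^3/\{\pm1\}$. In either class, a \emph{minimizer} is a map in $H^1_{\rm loc}$ whose energy cannot be lowered by a compactly supported modification. We wish to describe the \emph{defect set} $Z=\{u=0\}$ of a minimizer and the behavior of $u$ near it.

When $\rho$ is frozen one obtains the Dirichlet energy of maps into $S^2$, for which the answer is classical. The singularities are isolated \cite{SU}. Brezis, Coron and Lieb \cite{BCL} proved that every singular tangent map is $Rx/|x|$ with $R\in O(3)$. Almgren and Lieb \cite{AL} classified the minimizers in $\R^3$ and bounded the distance between singularities from below.

Much less is known for \eqref{eq:E}. Lin \cite{L89,L91} proved that minimizers are H\"older continuous and that $Z$ has dimension at most one. Hardt and Lin \cite{HL} classified the tangent maps that depend on two variables. They deduced that $Z$ is discrete for vector fields, and introduced line fields in order to account for the line defects seen in experiments. For line fields, Alper, Hardt and Lin \cite{AHL} proved that $Z$ is locally a finite union of points and H\"older curves \emph{with finitely many crossings}, and Alper \cite{A} proved that the curves have finite length. These works do not determine the tangent maps that depend on three variables. They therefore leave open what a point defect looks like and whether crossings occur. The analogy with harmonic maps is not a safe guide here: Golovaty and Shafrir \cite{GS} found that for maps from $\R^2$ to $\R^2$ the energy $E_\ve$ has minimizing defects of every degree, for every $\ve$.

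There are two explicit minimizers with defects (see the Appendix). Let $\beta>0$ be given by $\beta(\beta+1)=2\ve^2$, and set
\[
U(x)=|x|^\beta\frac x{|x|},\qquad
V(r\cos\theta,r\sin\theta,x_3)=\pm\,r^{\ve/2}\Big(\cos\frac\theta2,\sin\frac\theta2,0\Big).
\]
A \emph{hedgehog}, respectively a \emph{disclination}, is a map obtained from $U$, respectively $V$, by an isometry of the domain, an orthogonal transformation of the target and multiplication by a positive constant. Our first result concerns vector fields.

\begin{theorem}\label{th:1}
Let $\ve^2\le3/8$. A nonconstant map $u:\R^3\to\R^3$ is a minimizer if and only if it is a hedgehog.
\end{theorem}

In particular, every defect of a minimizing vector field has degree $\pm1$. Some restriction on $\ve$ is necessary.

\begin{proposition}\label{pr:five}
If $\ve<1$ is close enough to $1$, there is a homogeneous minimizer $u:\R^3\to\R^3$ whose only zero has degree $5$.
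\end{proposition}

Our main result is the classification for line fields.

\begin{theorem}\label{th:2}
There is an absolute constant $\ve_0>0$ such that, for $\ve\le\ve_0$, a nonconstant map $u:\R^3\to\PP$ is a minimizer if and only if it is a hedgehog or a disclination.
\end{theorem}

As neither theorem assumes a growth bound, they give information on arbitrary minimizers that is independent of the boundary data. We write $d(a)=\dist(a,\partial\Omega)$.

\begin{theorem}\label{th:3}
Let $u\not\equiv0$ be a minimizing line field in $\Omega$, with $\ve\le\ve_0$. Then $Z=Z_0\cup Z_1$, where all tangent maps at points of $Z_0$ are hedgehogs and all tangent maps at points of $Z_1$ are disclinations. For some $c>0$ depending only on $\ve$:
\begin{itemize}
\item[\rm(i)] if $a\in Z_0$, then $Z\cap B_{cd(a)}(a)=\{a\}$;
\item[\rm(ii)] if $a\in Z_1$, then $Z\cap B_{cd(a)}(a)$ lies in a single embedded open arc contained in $Z_1$.
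\end{itemize}
Thus defect lines neither cross, branch nor end in $\Omega$. The number of components of $Z$ that meet a compact set $\mathcal K\subset\Omega$ is at most $C(\ve,\mathcal K,\Omega)$. The same holds for vector fields when $\ve^2\le3/8$, with $Z_1=\emptyset$.
\end{theorem}

\begin{remark}
We obtain $\ve_0$ by compactness, and we do not know the optimal range of $\ve$ in Theorems \ref{th:1} and \ref{th:2}. Crossings do occur at $\ve=1$. Indeed, Taubes and Wu \cite{TW} constructed homogeneous line fields with zero divergence and curl that branch along four or more rays, and such fields minimize $E_1$ (see the Appendix).
\end{remark}

The energy \eqref{eq:E} is Ericksen's one-constant energy $\int k|\nabla s|^2+s^2|\nabla n|^2$ from \cite{E}, with $s=\rho\ge0$ and $k=\ve^{-2}$. Thus Theorem \ref{th:1} covers all $k\ge8/3$. As in \cite{AHL,GS}, we omit the bulk potential, which disappears under blow-up at a defect.

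The proofs have three main ingredients. The first is a Hardy inequality. For minimizing vector fields it reads $\int g^2|\nabla n|^2\le8\int|\nabla g|^2$, and it is sharp for the hedgehog. We obtain it by averaging over a family of competitors, a device that goes back to \cite{BCL} and to Hardt, Kinderlehrer and Lin \cite{HKL}. The second is a gluing lemma in the manner of Luckhaus \cite{Lu}. It shows that for small $\ve$ a tangent map vanishes on at most two rays. Related interpolations were used for the Landau--de Gennes energy by Canevari \cite{C}, who raised the question of branching for the limiting defect set of that model.

The third ingredient handles the tangent maps with two rays. These cannot be treated by perturbation alone, since the limiting equation has solutions other than the director of $V$. They are Gauss maps of the constant mean curvature cylinders known as bubbletons \cite{SW,HKS}, and would describe a point defect sitting on a line. We use the family of flat connections of a harmonic map \cite{U,H} to construct, for any nontrivial limit, a test function that violates the Hardy inequality.

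The paper is organized as follows. Section \ref{s:pre} collects known facts, and Theorem \ref{th:1} is proved in Section \ref{s:1}. Sections \ref{s:line} and \ref{s:cyl} contain the second and third ingredients. Theorems \ref{th:2} and \ref{th:3} are proved in Sections \ref{s:2} and \ref{s:3}, and Proposition \ref{pr:five} in Section \ref{s:five}.

\section{Preliminaries}\label{s:pre}
All minimizers are assumed not to vanish identically. For a line field, $n$ is a unit vector field defined locally, up to sign, on $\Omega\setminus Z$. We write
\[
\langle\partial_iu,\partial_ju\rangle=\partial_i\rho\,\partial_j\rho+\ve^2\rho^2\,\partial_in\cdot\partial_jn,\qquad e(u)=|\nabla\rho|^2+\ve^2\rho^2|\nabla n|^2 .
\]
From now on ``energy'' means $\int e(u)=\ve^2E_\ve(u)$. The tangential part of $e(u)$ on a sphere is denoted by $e_T$. We set
\[
D(a,r)=\int_{B_r(a)}e(u),\qquad H(a,r)=\int_{\partial B_r(a)}\rho^2,\qquad N(a,r)=\frac{rD(a,r)}{H(a,r)} .
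\]
A map is \emph{normalized} if $H(0,1)=4\pi$, and $u_{a,r}$ is the normalized multiple of $u(a+r\,\cdot)$. A \emph{cone} is a normalized minimizer in $\R^3$ that is homogeneous of some degree $\alpha>0$. The following facts are from \cite{L89,L91,HL}; see also \cite[Sections 2 and 3]{AHL}.

\begin{proposition}\label{pr:known}
Fix $\ve\in(0,1)$ and let $u$ be a minimizer.

{\rm(a)} The map $u$ is continuous. Away from $Z$ it is real analytic and
\begin{equation}\label{eq:EL}
\Delta\rho=\ve^2|\nabla n|^2\rho,\qquad\Delta n+|\nabla n|^2n=-2\nabla\ln\rho\cdot\nabla n .
\end{equation}
In the sense of distributions in $\Omega$, $\Delta\rho^2=2e(u)$ and $\sum_i\partial_i\big(e(u)\delta_{ij}-2\langle\partial_iu,\partial_ju\rangle\big)=0$.

{\rm(b)} We have $H>0$, $(H/r^2)'=2D/r^2$ and $(D/r)'=\frac2r\int_{\partial B_r(a)}\langle\partial_ru,\partial_ru\rangle$. The frequency $N(a,\cdot)$ is nondecreasing. It equals a constant $\alpha$ if and only if $u$ is homogeneous of degree $\alpha$ about $a$.

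{\rm(c)} A sequence of normalized minimizers in $B_{R_j}$, with $R_j\to\infty$ and $N(0,R_j)$ bounded, has a subsequence converging locally uniformly and in $H^1_{\rm loc}$ to a minimizer. In particular, if $a\in Z$, the limits of $u_{a,r}$ as $r\to0$ (the tangent maps) are cones of degree $N(a,0^+)$.

{\rm(d)} For vector fields $Z$ is discrete. For line fields $Z$ has dimension at most one, and a cone that is invariant under translations in some direction is a disclination.
\end{proposition}

Let $u$ be a nonconstant minimizer in $\R^3$. By (b) and the subharmonicity of $\rho^2$, the number $N_\infty=\lim_{r\to\infty}N(a,r)$ is the growth exponent of $\sup_{B_r}\rho$, so it is independent of $a$. If it is finite, the limits of $u_{0,r}$ as $r\to\infty$ are cones of degree $N_\infty$.

Now let $u$ be a cone of degree $\alpha$. Its tangent maps at a zero $b\ne0$ are invariant in the direction of $b$. Hence
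\begin{equation}\label{eq:pinch}
N(a,r)\le\alpha\ \text{ for all }a,r,\qquad N(b,0^+)=\ve/2\ \text{ for all }b\in Z\setminus\{0\}.
\end{equation}
Put $\lambda=\alpha(\alpha+1)$. On $S^2$ the second equation in \eqref{eq:EL} is unchanged, and
\begin{equation}\label{eq:sphere}
\Delta\rho=(\ve^2|\nabla n|^2-\lambda)\rho\ \text{ on }S^2\setminus Z,\qquad\tfrac12\Delta\rho^2=e_T-\lambda\rho^2\ \text{ on }S^2 .
\end{equation}

\begin{lemma}\label{le:bal}
Every cone satisfies $\int_{S^2}e_T=4\pi\lambda$ and $\int_{S^2}e_T\,\omega\,d\omega=0$.
\end{lemma}
\begin{proof}
Testing \eqref{eq:sphere} with $1$ and with $\omega$ gives the first identity and $\int e_T\omega=(\lambda-1)\int\rho^2\omega$. The tensor in Proposition \ref{pr:known}(a) has zero flux through $S^2$, that is,
\[
\int_{S^2}(e_T+\alpha^2\rho^2)\,\omega=\int_{S^2}\big(2\alpha^2\rho^2\omega+\alpha\nabla_{S^2}\rho^2\big).
\]
Since $\int\nabla_{S^2}\rho^2=2\int\rho^2\omega$, this gives $\int e_T\omega=(\lambda+\alpha)\int\rho^2\omega$. So both integrals vanish.
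\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{s:1}
In this section $\ve^2\le3/8$, which is equivalent to $\beta\le1/2$.

\subsection{A sharp Hardy inequality}
\begin{proposition}\label{pr:hardy}
There are constants $\kappa_\ve$, with $\kappa_\ve\to3$ as $\ve\to0$, for which the following holds. Let $u$ be a minimizer and $m$ a smooth unit vector field on an open set $O\subset\Omega\setminus Z$. If $u$ is a line field, assume instead that the pair $(n,m)$ is well defined on $O$ up to a common sign. Then
\begin{equation}\label{eq:hardy}
\int g^2|\nabla n|^2\le8\int|\nabla g|^2+\kappa_\ve\int g^2|\nabla m|^2\qquad\forall g\in C_c^\infty(O).
\end{equation}
\end{proposition}

\begin{proof}
For $y\ne0$ let $Q_y(\xi)=|y|^{2\beta-2}(\beta^2|\xi^\parallel|^2+\ve^2|\xi^\perp|^2)$, where $\xi^\parallel$ and $\xi^\perp$ are the components of $\xi$ parallel and orthogonal to $y$. Then $e(U\circ v)=\sum_iQ_v(\partial_iv)$.

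Fix orthonormal vectors $n,n'$. Let $\mathbb E$ denote the average over all orthonormal pairs $(p,p')$, and for $\tau\ge0$ set
\[
A=\mathbb E|n-\tau p|^{2\beta},\quad F=\mathbb E\,Q_{n-\tau p}(n')-\ve^2A,\quad G=\mathbb E\,Q_{n-\tau p}(p),\quad G_1=\mathbb E\,Q_{n-\tau p}(p').
\]
These are continuous functions of $\tau$ alone, and
\[
A(\tau)=\frac{(1+\tau)^{2\beta+2}-|1-\tau|^{2\beta+2}}{4(\beta+1)\tau}
\]
is of class $C^2$. Near $0$ all four functions are smooth and even, with $A(0)=1$ and $F(0)=0$. At infinity, $A$, $\tau A'$, $F$, $\tau^2G$ and $\tau^2G_1$ are $O(\tau^{2\beta})$.

\step{Step 1: The competitors.}
Given a locally Lipschitz function $\tau\ge0$ and $R\in SO(3)$, let
\[
u_R=\rho\,U(n-\tau Rm).
\]
This is well defined for line fields too, because $U$ is odd. With $p=Rm$ and $y=n-\tau p$,
\[
e(u_R)=|y|^{2\beta}|\nabla\rho|^2+\rho\nabla\rho\cdot\nabla|y|^{2\beta}+\rho^2\sum_iQ_y\big(\partial_in-p\,\partial_i\tau-\tau R\,\partial_im\big).
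\]
We average over $R$ at a fixed point. Composing $R$ on the right with the half turn about $m$ shows that the mixed terms containing $R\,\partial_im$ have zero average. Composing it on the left with the half turn about $n$ does the same for the remaining mixed term. Using the equation for $\rho$ we obtain
\begin{equation}\label{eq:avg}
\fint e(u_R)\,dR=\Div\big(A(\tau)\rho\nabla\rho\big)+\rho^2\big(F(\tau)|\nabla n|^2+G(\tau)|\nabla\tau|^2+\tau^2G_1(\tau)|\nabla m|^2\big).
\end{equation}
Suppose $\tau$ has compact support in $O$. Then $u_R=u$ outside that support, and by \eqref{eq:avg} $u_R$ has finite energy there for a.e.\ $R$. It belongs to $H^1_{\rm loc}$, as one sees by replacing $|y|^\beta$ with $(|y|^\beta-\delta)_+$ and letting $\delta\to0$. Since $e(u)=\Div(\rho\nabla\rho)$, minimality gives
\begin{equation}\label{eq:min}
\int\rho^2\big(F(\tau)|\nabla n|^2+G(\tau)|\nabla\tau|^2+\tau^2G_1(\tau)|\nabla m|^2\big)\ge0 .
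\end{equation}

\step{Step 2: An identity.}
Apply \eqref{eq:avg} with $u=U$, $m$ constant and $\tau=1/|x|$. Then $u_R=U(x-Rm)$, so $e(u_R)=\frac12\Delta|u_R|^2$, and the left-hand side equals $\frac12\Delta(\rho^2A(\tau))$. Thus
\[
\rho^2\big(2F|x|^{-2}+G|x|^{-4}\big)=\tfrac12\Div\big(\rho^2\nabla A(\tau)\big).
\]
In the variable $\tau$ this reads
\begin{equation}\label{eq:id}
(2F+\tau^2G)\,\tau^{-2-2\beta}=\tfrac12\big(\tau^{-2\beta}A'\big)' .
\end{equation}

\step{Step 3: Integration over the amplitude.}
Let $q=1+2\beta$, so that $q^2=1+8\ve^2$. Assume first that $\beta<1/2$, and put
\[
I=\int_0^\infty G\,\tau^{-2\beta}d\tau,\qquad I_1=\int_0^\infty G_1\tau^{-2\beta}d\tau,\qquad\kappa_\ve=\frac{2q^2I_1}{I}.
\]
The function $\tau^{-2\beta}A'$ vanishes at $0$ and at $\infty$, so \eqref{eq:id} gives $\int_0^\infty F\tau^{-1-q}d\tau=-I/2$. All three integrals converge absolutely. For $f\in C_c^\infty(O)$ we take $\tau=t|f|^{2/q}$ in \eqref{eq:min} and integrate over $t>0$ against $t^{-1-q}dt$. The result is
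\begin{equation}\label{eq:weighted}
q^2\int\rho^2f^2|\nabla n|^2\le8\int\rho^2|\nabla f|^2+\kappa_\ve\int\rho^2f^2|\nabla m|^2 .
\end{equation}
If $\beta=1/2$, then $A=1+\tau^2/3$ for $\tau<1$, and \eqref{eq:id} gives $2F=-\tau^2G$ there. In this case \eqref{eq:weighted}, with $\kappa_\ve=8G_1(0)/G(0)$, follows on taking $\tau=t|f|$ and letting $t\to0$.

Now let $f=g/\rho$. By \eqref{eq:EL}, $\int\rho^2|\nabla f|^2=\int|\nabla g|^2+\ve^2\int g^2|\nabla n|^2$. Since $q^2-8\ve^2=1$, we get \eqref{eq:hardy}.

\step{Step 4: The limit of $\kappa_\ve$.}
For $a\in\R^3$ let $\theta_0,\theta_1,\gamma$ be the angles of the triangle $0,n,a$ at these three vertices. Since $\beta/\ve\to0$, dominated convergence gives
\[
\frac{4\pi}{\ve^2}(I+2I_1)\to\int_{\R^3}\frac{2\,da}{|a|^2|a-n|^2},\qquad\frac{4\pi}{\ve^2}I\to\int_{\R^3}\frac{\sin^2\gamma\,da}{|a|^2|a-n|^2}.
\]
After integration about the axis, the measure $|a|^{-2}|a-n|^{-2}da$ becomes $2\pi\,d\theta_0\,d\theta_1$ on the triangle $\theta_0+\theta_1<\pi$. The two limits are therefore $2\pi^3$ and $\pi^3/2$. Hence $2I_1/I\to3$.
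\end{proof}

If $u$ is a cone and $m$ is homogeneous of degree zero, we may separate variables in \eqref{eq:hardy}. As $\inf\int\varphi'^2r^2dr/\int\varphi^2dr=1/4$ over $\varphi\in C_c^\infty(0,\infty)$, we find
\begin{equation}\label{eq:hardyS}
\int_{S^2}g^2|\nabla n|^2\le\int_{S^2}\big(8|\nabla g|^2+2g^2+\kappa_\ve g^2|\nabla m|^2\big)\qquad\forall g\in C_c^\infty(O\cap S^2).
\end{equation}

\subsection{Cones with an isolated zero}
\begin{proposition}\label{pr:point}
For vector fields and for line fields, a cone with $Z=\{0\}$ is a hedgehog.
\end{proposition}
\begin{proof}
Since $S^2$ is simply connected, $n$ is an analytic map $S^2\to S^2$. It is not constant, for otherwise \eqref{eq:sphere} would give $\lambda=0$. Let $J$ be its Jacobian. We claim that, whatever the degree of $n$,
\begin{equation}\label{eq:area}
\int_{S^2}|J|\ge4\pi .
\end{equation}
Consider the graph $\Phi=(n,\mathrm{id})$ in $S^2\times S^2$, where the metric of the second factor is multiplied by $\delta^2$. Its area element is $W=(J^2+\delta^2|\nabla n|^2+\delta^4)^{1/2}$. With $X=-2\nabla\ln\rho$, the tension field of $\Phi$ is $(dn(X),0)=d\Phi(X)-(0,X)$, so its normal part has length at most $\delta|X|$. In a frame orthonormal for the round metric, the second fundamental form $h$ of the graph therefore satisfies
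\[
h_{11}\cdot h_{22}-|h_{12}|^2\le\tfrac14|h_{11}+h_{22}|^2\le C\delta^2 .
\]
By the Gauss equation, the curvature of the graph is at most $(J^2+C\delta^2)/W^2$. The Gauss--Bonnet theorem gives
\[
4\pi\le\int_{S^2}|J|+C\int_{S^2}\frac{\delta}{(|\nabla n|^2+\delta^2)^{1/2}} .
\]
As $\nabla n\ne0$ a.e., \eqref{eq:area} follows on letting $\delta\to0$.

Taking $m$ constant and $g=1$ in \eqref{eq:hardyS}, we obtain $8\pi\le2\int|J|\le\int|\nabla n|^2\le8\pi$. So $g=1$ is an extremal for \eqref{eq:hardyS}, and its Euler--Lagrange equation reads $|\nabla n|^2\equiv2$. Then $|J|\equiv1$, so $n$ is a local isometry of $S^2$ and hence belongs to $O(3)$. Finally, $\rho>0$ solves $-\Delta\rho=(\lambda-2\ve^2)\rho$ on $S^2$. So $\rho$ is constant and $\alpha=\beta$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:1}}
\begin{lemma}\label{le:freq1}
A minimizing vector field satisfies $N(a,r)\le C$ for $r\le d(a)/8$, with $C$ absolute.
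\end{lemma}
\begin{proof}
Take $a=0$ and $r=1$. Multiply $\Delta\ln\rho+|\nabla\ln\rho|^2=\ve^2|\nabla n|^2$ by $g^2$ and use \eqref{eq:hardy} with $m$ constant. This gives $\int g^2|\nabla\ln\rho|^2\le C\int|\nabla g|^2$. Since $Z$ is discrete, the inequality extends to all $g\in C_c^\infty(B_8)$, and $\ln\rho\in H^1_{\rm loc}(B_8)$. By Poincar\'e's inequality, $\ln\rho$ is bounded in $BMO(B_4)$.

We now use the local maximum principle for the subharmonic function $\rho^2$, the John--Nirenberg inequality and Jensen's inequality. For a small $p>0$ they give
\[
\sup_{B_2}\rho\le C\Big(\fint_{B_3}\rho^p\Big)^{1/p}\le C\exp\fint_{B_1}\ln\rho\le CH(0,1)^{1/2}.
\]
The lemma follows, since $H(0,2)\ge4^{1+N(0,1)}H(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
By Propositions \ref{pr:known}(d) and \ref{pr:point}, every cone is a hedgehog. Let $u$ be a nonconstant minimizer in $\R^3$. By Lemma \ref{le:freq1}, $N_\infty$ is finite. So $u_{0,r}$ converges to a hedgehog along a sequence $r\to\infty$, and $N_\infty=\beta$. In particular $u$ has nonzero degree on a large sphere, and vanishes at some point $a$. Then $N(a,0^+)=\beta=N_\infty$, so $u$ is homogeneous about $a$ and is a hedgehog. The converse is proved in the Appendix.
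\end{proof}

\section{Line fields: preliminary estimates}\label{s:line}
In Sections \ref{s:line}--\ref{s:2}, constants denoted by $C$ are independent of $\ve$.

\subsection{A gluing lemma}
\begin{lemma}\label{le:fill}
A loop $\gamma\in H^1(S^1;\PP)$ without zeros has an extension to the unit disc with energy at most $C\big(\int_{S^1}e(\gamma)+\ve\max|\gamma|^2\big)$. If $\gamma$ is orientable, the factor $\ve$ may be replaced by $\ve^2$.
\end{lemma}
\begin{proof}
Write $\gamma=\pm\rho n$, with $n:[0,2\pi]\to S^2$, and let $M=\max\rho$. If $n(2\pi)=n(0)$, let $m\equiv n(0)$. Otherwise let $m$ be a half great circle from $n(0)$ to $-n(0)$, traversed at constant speed.

For $a\in B_{1/2}$ let $\Pi_a$ be the projection onto $S^2$ along rays from $a$, so that $|D\Pi_a(y)|\le C/|y-a|$. The homotopy $\Pi_a((1-t)n+tm)$, $t\in[0,1]$, fixes the endpoints. As in \cite{HKL}, averaging over $a$ yields a choice for which its Dirichlet integral with weight $\rho^2$ is at most $C\int\rho^2(|n'|^2+1)$.

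We use this homotopy on a first annulus. On a second annulus we interpolate linearly between $\rho$ and $M$. The energy so far is at most $C(\int e(\gamma)+\ve^2M^2)$. We fill the remaining disc by a constant in the orientable case. In the other case we use a disclination, which has energy $\pi\ve M^2$.
\end{proof}

For $v\in H^1(S^2;\PP)$ we write $T(v)=\int_{S^2}e(v)$ and $H(v)=\int_{S^2}|v|^2$.

\begin{lemma}\label{le:glue}
Let $\delta\in(0,1/2]$, and let $v,v'\in H^1(S^2;\PP)$ be continuous maps whose zero sets have zero length. There is a line field on $B_1\setminus B_{1-\delta}$, with traces $v$ and $v'(\cdot/(1-\delta))$, whose energy is at most
\begin{equation}\label{eq:glue}
C\delta\big(T(v)+T(v')\big)+\frac C\delta\int_{S^2}(|v|-|v'|)^2+\frac{C\ve}\delta\big(H(v)+H(v')\big).
\end{equation}
Moreover, for each finite set $P\subset S^2$ there is $r=r(P,\delta)>0$ with the following property. Suppose that, outside the $r$-neighborhood of $P$, the maps $v,v'$ have no zeros and are orientable along the same loops. Then $\ve$ may be replaced by $\ve^2$ in \eqref{eq:glue}.
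\end{lemma}
\begin{proof}
Divide $S^2$ into cells that are uniformly bi-Lipschitz to squares of side $\delta$. By averaging over rotations of this grid, we may assume that its $1$-skeleton avoids the zeros and that $v,v'$ are of class $H^1$ on it. We may also assume that each integrand in \eqref{eq:glue} has integral over the skeleton at most $C/\delta$ times its integral over $S^2$.

Identify the shell with $S^2\times[0,\delta]$. Above each vertex, interpolate the moduli linearly and join the directors by an arc of length at most $\pi$. Fill the face above each edge $\ell$ by Lemma \ref{le:fill}. Since $\max_\ell f^2\le C\int_\ell(\delta^{-1}f^2+\delta|\nabla f|^2)$, the energy of this face is at most
\[
C\int_\ell\Big(\delta\big(e(v)+e(v')\big)+\frac1\delta(|v|-|v'|)^2+\frac\ve\delta(|v|^2+|v'|^2)\Big).
\]
In each three-dimensional cell use the extension that is homogeneous of degree zero about the center. Its energy is at most $C\delta$ times the energy on the boundary of the cell. Summation gives \eqref{eq:glue}.

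For the last assertion, the skeleton can also be made to avoid the $r$-neighborhood of $P$ if $r$ is small. On the skeleton, the pair of directors $(n,n')$ can then be defined up to a common sign. If we join $n$ to $n'$ in $S^2$ above each vertex, all the loops to be filled are orientable.
\end{proof}

\subsection{Bounds for the frequency}
\begin{lemma}\label{le:pos}
There is $\theta<1$ such that the harmonic extension $h$ of any nonnegative $\rho\in H^1(S^2)$ satisfies $\int_{B_1}|\nabla h|^2\le\theta\,\|\rho\|_{L^2}\|\nabla\rho\|_{L^2}$.
\end{lemma}
\begin{proof}
Let $\|\rho\|_{L^2}=1$, and let $w_l$ be the squared norm of the component of $\rho$ in the spherical harmonics of degree $l$. Then $d:=\int|\nabla h|^2=\sum lw_l$, and
\[
\|\nabla\rho\|_{L^2}^2=d^2+d+\sum(l-d)^2w_l .
\]
If the lemma fails, there is a sequence with $d\to\infty$ and $\sum(l/d-1)^2w_l\to0$. Since $h\ge0$, we have $|\nabla h|\le3h/(1-|x|)$. Integrating $h\,\partial_rh$ over a sphere gives
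\[
\sum l\,r^{2l-1}w_l\le\frac3{1-r}\sum r^{2l}w_l .
\]
Take $r=1-4/d$ and divide by $d$. In the limit we get $e^{-8}\le\frac34e^{-8}$, a contradiction.
\end{proof}

\begin{proposition}\label{pr:freq}
For small $\ve$, every minimizing line field satisfies $N(a,r)\le C$ for $r\le d(a)/2$, and every cone has degree $\alpha\le C\ve$.
\end{proposition}
\begin{proof}
For a.e.\ $r$, the restriction $v$ of $u_{a,r}$ to $S^2$ is admissible in Lemma \ref{le:glue}. Let $h$ be the harmonic extension of $|v|$, and let $t=T(v)/4\pi$. We glue $v$ to $v'=\pm|v|e_1$, with $\delta=\min\{1/2,(\ve/t)^{1/2}\}$, and use a rescaling of $\pm he_1$ in $B_{1-\delta}$. By minimality,
\begin{equation}\label{eq:comp}
N(a,r)\le\frac1{4\pi}\int_{B_1}|\nabla h|^2+C\sqrt{\ve t}+C\ve .
\end{equation}
By Lemma \ref{le:pos} the right-hand side is at most $(\theta+C\sqrt\ve)\sqrt t+C\ve$. So there is $c>0$ such that $t\ge(1+c)N^2$ whenever $N\ge1$ and $\ve$ is small. The identities in Proposition \ref{pr:known}(b) give
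\[
rN'=2(t-N-N^2).
\]
Hence $rN'\ge cN^2$ whenever $N\ge\max\{1,2/c\}$. Since $N$ is finite for $r<d(a)$, the first assertion follows.

For a cone, $N=\alpha\le C$ and $t=\lambda$. By \eqref{eq:comp},
\[
\int_{B_1}|\nabla(\rho-h)|^2=\int_{B_1}|\nabla\rho|^2-\int_{B_1}|\nabla h|^2\le C\sqrt\ve .
\]
Along a sequence of cones with $\ve\to0$, the moduli therefore subconverge to a nonnegative harmonic function. It is homogeneous of degree $\lim\alpha$, and it is nonzero because the trace operator is compact. By the maximum principle, $\lim\alpha=0$. Thus $\alpha\le1/2$ for small $\ve$.

Finally, $\int|\nabla h|^2\le T(v)/2$, because $l\le l(l+1)/2$. So \eqref{eq:comp} gives $\alpha\le\frac34\alpha+C\sqrt{\ve\alpha}+C\ve$, whence $\alpha\le C\ve$.
\end{proof}

\subsection{The number of rays}
\begin{proposition}\label{pr:two}
Consider a sequence of cones with $Z\ne\{0\}$ and $\ve\to0$. Then $\alpha/\ve\to1/2$. Eventually $Z\cap S^2$ consists of exactly two points $p_\pm$, the line field is non-orientable around each of them, and $p_++p_-\to0$.
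\end{proposition}
\begin{proof}
It suffices to argue along subsequences. By \eqref{eq:pinch} and Proposition \ref{pr:freq}, we may assume that $4\alpha/\ve\to\Theta\in[2,\infty)$. We may also assume that $Z\cap S^2$ converges in Hausdorff distance to a set $P$.

\step{Step 1: A lower bound for $\Theta$.}
Take any sequence of rescalings $u_{a,r}$. Let $S\subset B_1$ be a finite union of segments, all of whose points are limits of zeros of $u_{a,r}$. We claim that
\begin{equation}\label{eq:length}
\operatorname{length}(S)\le\Theta .
\end{equation}
By \eqref{eq:pinch}, the energy of $u_{a,r}$ in $B_1$ is at most $4\pi\alpha=\pi\ve(\Theta+o(1))$. In particular $|u_{a,r}|\to1$ in $H^1(B_1)$. The frequency at each zero is at least $\ve/2$. So a ball in $B_1$ of fixed radius $t$, centered at a zero, carries energy at least $\pi\ve(2t+o(1))$. Packing $S$ with disjoint balls proves \eqref{eq:length}.

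With $a=0$ and $r=1$, we see that $P$ is finite and $\#P\le\Theta$.

\step{Step 2: An upper bound for $\Theta$.}
Let $P'\subset P$ consist of the points around which $u$ is non-orientable, on a fixed small circle. We may assume that $P'$ is the same along the sequence. It has an even number of elements. Group them in pairs in any way, and let $L$ be the total length of the resulting chords.

Let $z_i:\R^3\to\C$ be an isometric coordinate in the planes orthogonal to the $i$-th chord, vanishing on that chord. Set $f=\prod_iz_i$ (so $f=1$ if $P'$ is empty) and
\[
w=\pm|f|^{\ve/2}\big(\sqrt{f/|f|},\,0\big),\qquad\text{so that}\quad e(w)=\frac{\ve^2}4|f|^\ve\Big|\sum_i\frac{\nabla z_i}{z_i}\Big|^2 .
\]
For $i\ne j$ the function $|z_iz_j|^{-1}$ is integrable in $B_1$. The chords meet $S^2$ transversally and at distinct points. Hence, with $C$ depending on $P'$,
\[
\int_{B_1}e(w)\le\pi\ve L+o(\ve),\qquad T(w|_{S^2})\le C\ve,\qquad\big\||w|-1\big\|_{L^2(S^2)}\le C\ve .
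\]
By \eqref{eq:sphere} and Lemma \ref{le:bal}, $\|\Delta\rho^2\|_{L^1(S^2)}\le C\ve$. Therefore $\|\rho-1\|_{L^2(S^2)}\le\|\rho^2-1\|_{L^2(S^2)}\le C\ve$.

For fixed $\delta$, the last part of Lemma \ref{le:glue} eventually applies to $u$ and $w$. By minimality,
\[
4\pi\alpha\le\pi\ve L+o(\ve)+C\delta\ve+C\ve^2/\delta .
\]
Dividing by $\pi\ve$, and letting $\ve\to0$ and then $\delta\to0$, gives $\Theta\le L$.

\step{Step 3: Conclusion.}
We have $2\le\Theta\le L\le\#P'\le\#P\le\Theta$. So $P'=P$, and every chord of every pairing is a diameter. This forces $P$ to be a pair of antipodal points, and $\Theta=2$.

Suppose that two distinct zeros $a,b\in S^2$ satisfy $|a-b|\to0$. For the rescalings $u_{a,2|a-b|}$ we may then take $S$ to be the union of a diameter and a parallel chord. This contradicts \eqref{eq:length}. So there is exactly one zero near each point of $P$.
\end{proof}

\section{A rigidity theorem on the cylinder}\label{s:cyl}
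Let $\Sigma=(\R/\pi\mathbb Z)\times\R$, with coordinate $z=x+iy$. We call a smooth map $n:\R^2\to S^2$ \emph{twisted} if $n(x+\pi,y)=-n(x,y)$. We call it \emph{trivial} if it is a rotation of $n_0=(\cos x,\sin x,0)$. The Hopf differential of a map or function $f$ is $\chi(f)=|f_x|^2-|f_y|^2-2if_x\cdot f_y$.

We recall the linear system associated with $n$; see \cite{U,H}. Let $\bs$ be the triple of Pauli matrices, and put
\[
j_1=n\times n_x,\qquad j_2=n\times n_y,\qquad J=n\cdot(n_x\times n_y).
\]
For $\zeta\in\C^*$ let $K=\frac12(\zeta+\zeta^{-1})$ and $\mu=\frac12(\zeta-\zeta^{-1})$, so that $K^2-\mu^2=1$. For $\psi$ with values in $\C^2$, consider
\begin{equation}\label{eq:lax}
\psi_x=L_1\psi,\quad\psi_y=L_2\psi,\qquad
\begin{aligned}
L_1&=\tfrac12\big(i(K-1)j_1-\mu j_2\big)\cdot\bs,\\
L_2&=\tfrac12\big(i(K-1)j_2+\mu j_1\big)\cdot\bs .
\end{aligned}
\end{equation}
From $\partial_xj_2-\partial_yj_1=2Jn$ and $j_1\times j_2=Jn$ we get
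\begin{equation}\label{eq:curv}
\partial_yL_1-\partial_xL_2+[L_1,L_2]=-\tfrac\mu2\,(n\times\Delta n)\cdot\bs .
\end{equation}
If $n$ is twisted, the coefficients are $\pi$-periodic in $x$. Let $M_\zeta(x,y)\in SL_2(\C)$ be the monodromy of $\psi_x=L_1\psi$ from $(x,y)$ to $(x+\pi,y)$. It is holomorphic in $\zeta$, and its trace does not depend on $x$. For $|\zeta|=1$ the system is unitary, and \eqref{eq:curv} gives
\begin{equation}\label{eq:drift}
|\partial_y\tr M_\zeta|\le C\int_0^\pi|n\times\Delta n|\,dx .
\end{equation}
For a trivial map,
\begin{equation}\label{eq:trace}
\tr M_\zeta=2\cos\vartheta,\qquad\text{where }\vartheta=\tfrac\pi2(K-1).
\end{equation}

\begin{proposition}\label{pr:rigid}
Let $n$ be a twisted harmonic map with bounded gradient and $\chi(n)\equiv1$. Assume that \eqref{eq:trace} holds for $|\zeta|=1$, and that
\begin{equation}\label{eq:S}
\int_\Sigma g^2|\nabla n|^2\le\frac{25}2\int_\Sigma|\nabla g|^2+5\int_\Sigma g^2\qquad\forall g\in C_c^\infty(\Sigma).
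\end{equation}
Then $n$ is trivial.
\end{proposition}

\begin{proof}
By \eqref{eq:curv} the system \eqref{eq:lax} is compatible, and $\partial_xM_\zeta=[L_1,M_\zeta]$, $\partial_yM_\zeta=[L_2,M_\zeta]$. By analyticity, \eqref{eq:trace} holds for all $\zeta$. Suppose that $n$ is not trivial.

\step{Step 1: A Jordan block.}
We claim that $M_\zeta\ne(\cos\vartheta)I$ for some $\zeta$ such that $K$ is an odd integer with $|K|\ge3$. Assume not, and consider at a fixed point of $\Sigma$ the function
\[
\Xi(\zeta)=\frac{M_\zeta-(\cos\vartheta)I}{\sin\vartheta}.
\]
The denominator vanishes when $K$ is an odd integer. For $|K|\ge3$ these zeros are simple, so by assumption they are not poles. For $|\zeta|=1$ we have $M_\zeta\in SU(2)$, so $\Xi$ is unitary by \eqref{eq:trace}. Hence $\zeta=\pm1$ are not poles either, and $\Xi$ is holomorphic in $\C^*$.

As $\zeta^{\pm1}\to\infty$, we have $L_1=\frac{iK}2(j_1\pm ij_2)\cdot\bs+O(1)$. The matrix $(j_1\pm ij_2)\cdot\bs$ has eigenvalues $1$ and $-1$, because $\chi(n)=1$. Diagonalizing it smoothly along the period and applying Gronwall's lemma, we get $|M_\zeta|\le Ce^{\pi|\operatorname{Im}K|/2}$. When $|K|$ is a positive even integer, $|\sin\vartheta|\ge C^{-1}e^{\pi|\operatorname{Im}K|/2}$. By the maximum principle $\Xi$ is bounded in $\C^*$, and so it is independent of $\zeta$.

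Now $\partial_x\Xi=[L_1,\Xi]$ for all $\zeta$, and the functions $1,K,\mu$ are linearly independent. So the nonzero traceless matrix $\Xi$ commutes with $j_1\cdot\bs$ and with $j_2\cdot\bs$. Thus $n_x$ and $n_y$ are parallel. Together with $\chi(n)=1$, this gives $n_y=0$ and $|n_x|=1$. So $n$ is trivial, contrary to our assumption.

\step{Step 2: A bounded solution of \eqref{eq:lax}.}
Fix $\zeta$ as in Step 1. Then $\mu$ is real, $\mu^2\ge8$ and $\cos\vartheta=\pm1$. The matrix $M_\zeta\mp I$ is nilpotent and nonzero. At one point it therefore has the form $\xi\mapsto\det(\psi,\xi)\,\psi$ with $\psi\ne0$. Extend $\psi$ by \eqref{eq:lax}. Since $L_1$ and $L_2$ are traceless, the same formula holds at every point. Consequently $\psi(x+\pi,y)=\pm\psi(x,y)$. Moreover $|\psi|^2=|M_\zeta\mp I|$ is bounded, because $\nabla n$ is bounded.

\step{Step 3: Identities satisfied by $\psi$.}
Let $q=\psi^*\bs\psi\in\R^3$, $q_0=|q|=|\psi|^2$ and $q_n=q\cdot n$. From \eqref{eq:lax},
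\[
q_x=-\mu q_0j_2-(K-1)j_1\times q,\qquad q_y=\mu q_0j_1-(K-1)j_2\times q .
\]
It follows that $\nabla q_0=\mu(-j_2\cdot q,\ j_1\cdot q)$ and $\nabla q_n=K(n_x\cdot q,\ n_y\cdot q)$. Differentiating again,
\[
\Delta q_0=\mu^2|\nabla n|^2q_0-2\mu KJq_n,\qquad\Delta q_n=2\mu KJq_0-K^2|\nabla n|^2q_n .
\]
Since $|\nabla n|^4-4J^2=|\chi(n)|^2=1$, there is a bounded function $w$ with
\[
|n_x\mp j_2|^2=|\nabla n|^2\pm2J=e^{\pm2w}.
\]
The functions $\tau_\pm=q_0\pm\frac\mu Kq_n$ are positive. Using $n\times(n_x\mp j_2)=j_1\pm n_y$, we find
\begin{equation}\label{eq:tau}
|\nabla\tau_\pm|^2=\mu^2e^{\pm2w}(q_0^2-q_n^2),\qquad\Delta\tau_\pm=e^{\pm2w}(\mu^2q_0\mp\mu Kq_n).
\end{equation}
(The quotient $\tau_+/\tau_-$ is the one that appears in the classical Bianchi--B\"acklund transformation.)

Write $\tau_\pm=e^{a\pm v}$, and put
\[
s=\sinh v,\qquad c=\cosh v,\qquad b=w-v,\qquad W=\mu^2-s^2 .
\]
Then $q_0=e^ac$ and $\mu q_n=Ke^as$, so $\mu^2(q_0^2-q_n^2)=e^{2a}W$. In particular $W\ge0$, that is, $c\le|K|$. Now \eqref{eq:tau} becomes $|\nabla(a\pm v)|^2=e^{\pm2b}W$ and $\Delta(a\pm v)=\mp e^{\pm2b}sc$. Equivalently,
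\begin{equation}\label{eq:av}
\begin{aligned}
|\nabla a|^2+|\nabla v|^2&=W\cosh2b,&\qquad2\nabla a\cdot\nabla v&=W\sinh2b,\\
\Delta a&=-sc\sinh2b,&\Delta v&=-sc\cosh2b .
\end{aligned}
\end{equation}
Under $x\mapsto x+\pi$ the function $a$ is invariant and $v$ changes sign. The quantities $e^a$, $v$, $\nabla a$ and $\nabla v$ are bounded.

\step{Step 4: The test function.}
On $\Sigma$ define
\[
g=e^{a/5},\qquad Y=g^2\Big(\frac{13}5\nabla a+\ell\,v\nabla v\Big),\qquad\text{where }\ell=\frac{21}{5\mu^2}\le\frac{21}{40}.
\]
We claim that
\begin{equation}\label{eq:key}
g^2|\nabla n|^2-\frac{25}2|\nabla g|^2+\Div Y\ge\frac{26}5\,g^2 .
\end{equation}
Divided by $g^2$, the left-hand side equals
\[
\cosh(2b+2v)+\frac{27}{50}|\nabla a|^2+\ell|\nabla v|^2+\frac{2\ell}5v\,\nabla a\cdot\nabla v+\frac{13}5\Delta a+\ell v\Delta v .
\]
Since $\frac{27}{50}\ge\ell$, \eqref{eq:av} shows that this is at least $\mathcal A\cosh2b+\mathcal B\sinh2b$, where
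\[
\mathcal A=\frac{26}5+\theta s^2,\qquad\theta=2-\ell(1+v\coth v),\qquad\mathcal B=\frac\ell5vW-\frac35sc .
\]
The two terms of $\mathcal B$ have opposite signs, and $\frac\ell5|v|W\le|s|$. Hence $\mathcal B^2\le s^2\max\{1,\frac9{25}c^2\}$. There are two cases.
\begin{itemize}
\item If $|K|=3$, then $|v|\le\ln(3+\sqrt8)$, so $v\coth v<2$ and $\theta>2/5$. Thus $\mathcal A^2\ge(26/5)^2+4s^2$, while $\mathcal B^2\le\frac{81}{25}s^2$.
\item If $|K|\ge5$, then $v\coth v\le c\le|K|$, so $\theta\ge2-\frac{21}{5(|K|-1)}>3/5$. Thus $\mathcal A^2\ge(26/5)^2+s^2+\frac9{25}s^4$, while $\mathcal B^2\le s^2+\frac9{25}s^4$.
\end{itemize}
In both cases $\mathcal A>0$ and $\mathcal A^2-\mathcal B^2\ge(26/5)^2$. This proves \eqref{eq:key}.

Finally, let $\varphi(y)$ be a cutoff function equal to $1$ for $|y|\le t$ and to $0$ for $|y|\ge t+1$. Multiply \eqref{eq:key} by $\varphi^2$, integrate, and apply \eqref{eq:S} to $\varphi g$. Since $\nabla g/g$ and $Y/g^2$ are bounded, we obtain
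\[
\frac15\int_{\{|y|<t\}}g^2\le C\int_{\{t<|y|<t+1\}}g^2\qquad\forall t>0 .
\]
So $\int_{\{|y|<t\}}g^2$ grows exponentially in $t$. This is impossible, since $g$ is bounded.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{s:2}
The main point is the following.

\begin{proposition}\label{pr:line}
For small $\ve$, every cone with $Z\ne\{0\}$ is a disclination.
\end{proposition}

We consider a sequence of such cones with $\ve\to0$, and show that its terms are eventually disclinations. By Proposition \ref{pr:two}, after a rotation the zeros on $S^2$ are $p_\pm=(\eta,0,\pm\sqrt{1-\eta^2})$, with $\eta\to0$. We identify $\Sigma$ conformally with $S^2\setminus\{p_\pm\}$ by
\[
\omega=\frac{\big(\cos2x+\eta\cosh2y,\ \sqrt{1-\eta^2}\sin2x,\ \sqrt{1-\eta^2}\sinh2y\big)}{\cosh2y+\eta\cos2x}.
\]
The round metric becomes $\Gamma|dz|^2$, where
\[
\Gamma=\frac{4(1-\eta^2)}{(\cosh2y+\eta\cos2x)^2}=(1+O(\eta))\,\Gamma_0,\qquad\Gamma_0=\frac4{\cosh^22y}.
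\]
The director becomes a twisted map. Put $\phi=\ve^{-1}\ln\rho$ and $\Lambda=\lambda/\ve$, so that $\Lambda\to1/2$. In the flat metric of $\Sigma$,
\begin{equation}\label{eq:sys}
\Delta\phi=\ve(|\nabla n|^2-|\nabla\phi|^2)-\Lambda\Gamma,\qquad\Delta n+|\nabla n|^2n=-2\ve\nabla\phi\cdot\nabla n .
\end{equation}
Since $n_0$ is twisted too, we may take $m=n_0$ in \eqref{eq:hardyS}. This gives
\begin{equation}\label{eq:hardyC}
\int_\Sigma g^2|\nabla n|^2\le\int_\Sigma\big(8|\nabla g|^2+(2\Gamma+\kappa_\ve)g^2\big)\qquad\forall g\in C_c^\infty(\Sigma).
\end{equation}
The disclination $V$ corresponds to $\eta=0$, $n=n_0$, and to
\[
\phi_0=-\tfrac12\ln\cosh2y,\qquad\Lambda_0=\tfrac12+\tfrac\ve4 .
\]
We set $\xi=\phi-\phi_0$.

A bar will denote the average in $x$. For functions $f$ on $\Sigma$ with bounded gradient,
\begin{equation}\label{eq:ell}
\|\nabla f\|_{C^{0,1/2}}\le C\big(\|\Delta f\|_\infty+\|\bar f'\|_\infty\big).
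\end{equation}
Indeed, $f-\bar f$ is bounded, and the Green function acting on functions with zero average in $x$ decays exponentially.

\subsection{Uniform estimates}
\begin{lemma}\label{le:bd}
Eventually $|\nabla\phi|\le C$, and each derivative of $n$ is bounded on $\Sigma$, uniformly in $\ve$.
\end{lemma}
\begin{proof}
We first bound $f=|\nabla n|+|\nabla\ln\rho|$. If no bound holds, the usual point selection gives a subsequence and points $z_j$ such that $f(z_j)\ge j^2$ and $f\le2f(z_j)$ within distance $j/f(z_j)$ of $z_j$. Rescale the variables by $f(z_j)$ and divide $\rho$ by $\rho(z_j)$. By \eqref{eq:sys}, a subsequence converges in $C^1_{\rm loc}(\R^2)$.

The limit of $\rho$ is positive and harmonic, hence constant. By \eqref{eq:hardyC} the limit of $n$ satisfies $\int g^2|\nabla n|^2\le8\int|\nabla g|^2$ on $\R^2$, so a logarithmic cutoff shows that it is constant too. This contradicts the normalization at $z_j$.

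So $f\le C$, and elliptic estimates bound the higher derivatives of $n$ and $\ln\rho$. Liouville's theorem, applied in the same way to translates of $\rho$, now gives $\|\nabla\ln\rho\|_\infty\to0$.

The function $p=\ve\bar\phi'$ satisfies $p'+p^2\le C\ve^2$ on all of $\R$. This forces $|p|\le C\ve$, since otherwise $p$ would blow up in one of the two directions. By \eqref{eq:ell},
\[
\|\nabla\ln\rho\|_\infty\le C\big(\ve+\|\nabla\ln\rho\|_\infty^2\big),
\]
and therefore $\|\nabla\ln\rho\|_\infty\le C\ve$.
\end{proof}

Let $X=|\nabla n|^2-|\chi(n)|\ge0$ and $\delta=\|\nabla\xi\|_{C^{0,1/2}(\Sigma)}$.

\begin{lemma}\label{le:hopf}
We have $|\chi(n)+\chi(\phi)|\le Ce^{-|y|}$. Moreover $\ve\int_\Sigma X\to0$ and $\delta\to0$.
\end{lemma}
\begin{proof}
Since $\rho^2$ is subharmonic in $\R^3$, we have $\rho\le C$ on $S^2$. The normalization and Lemma \ref{le:bd} give $\rho\ge C^{-1}e^{-C\ve|y|}$. By \eqref{eq:sys}, the function $h=\rho^2(\chi(n)+\chi(\phi))$ satisfies
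\[
h_{\bar z}=-2\Lambda\Gamma\rho^2\phi_z=O(e^{-4|y|}).
\]
It tends to zero at both ends of $\Sigma$, because $\rho$ does. The Cauchy kernel of $\Sigma$ is $\pi^{-1}\cot z$, and $\cot z=\mp i+O(e^{-2|y|})$ as $y\to\pm\infty$. Hence $\int h_{\bar z}=0$, $h$ is the convolution of $h_{\bar z}$ with this kernel, and $|h|\le Ce^{-2|y|}$. This proves the first assertion.

As $|\chi(\phi)|=|\nabla\phi|^2$, it follows that $|\nabla n|^2-|\nabla\phi|^2=X+O(e^{-|y|})$. Since $\phi_0''=-\Gamma_0/2$, we get
\[
\Delta\xi=\ve X+o(1)\,e^{-|y|}.
\]
The bounded function $\bar\xi'$ therefore has limits at $\pm\infty$. For each fixed cone, $N(p_\pm,0^+)=\ve/2$ implies $\rho=O(|\omega-p_\pm|^{\ve/2})$, so $\xi$ is bounded above. Thus $\bar\xi'(+\infty)\le0\le\bar\xi'(-\infty)$. Integrating the last equation gives $\ve\int X\to0$ and $\|\bar\xi'\|_\infty\to0$. Then $\delta\to0$ by \eqref{eq:ell}.
\end{proof}

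\subsection{Convergence of the director}
\begin{lemma}\label{le:conv}
For any numbers $y_\ve$, a subsequence of $n(\cdot,\cdot+y_\ve)$ converges in $C^\infty_{\rm loc}$ to a trivial map.
\end{lemma}
\begin{proof}
By Lemma \ref{le:bd} and \eqref{eq:sys}, a subsequence converges to a twisted harmonic map $n_*$ with bounded gradient. We check the other hypotheses of Proposition \ref{pr:rigid}.

The function $\chi(n_*)$ is bounded and holomorphic, hence constant. By Lemma \ref{le:hopf}, $\chi(n)=\tanh^22y+O(e^{-|y|})+o(1)$. So the constant is $1$.

The positive function $(\cosh2y)^{-1/3}$ solves $-f''+\frac49f=\frac49\Gamma_0f$. Therefore
\[
\int_\Sigma2\Gamma_0g^2\le\frac92\int_\Sigma g_y^2+2\int_\Sigma g^2 .
\]
Inserting this in \eqref{eq:hardyC} gives a translation invariant inequality. Since $\kappa_\ve\to3$, its limit is \eqref{eq:S}.

It remains to prove \eqref{eq:trace}. As $\ve\int X\to0$, we can choose $T_\ve\to\infty$ with $\ve T_\ve\to0$ and $T_\ve^{-1}\int X\to0$. There are then $y_\ve'$ with $|y_\ve'-y_\ve|\le T_\ve$ and $\int_{\{|y-y'_\ve|<1\}}X\to0$. Any limit of $n(\cdot,\cdot+y_\ve')$ is harmonic and has $|\nabla n|^2=\chi(n)=1$ for $|y|<1$, so it is trivial there. Thus, for $|\zeta|=1$, the trace of $M_\zeta$ at height $y_\ve'$ tends to $2\cos\vartheta$. By \eqref{eq:sys}, $|n\times\Delta n|\le C\ve$. So by \eqref{eq:drift}, the traces at heights $y_\ve$ and $y_\ve'$ differ by at most $C\ve T_\ve\to0$.
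\end{proof}

\subsection{Proof of Proposition \ref{pr:line}}
We show that eventually $\delta=0$.

\step{Step 1: The director.}
The map $v=n_y$ satisfies
\[
\Delta v+|\nabla n|^2v+2(\nabla n\cdot\nabla v)\,n=-2\ve\,\partial_y(\phi_yv+\xi_xn_x).
\]
Schauder estimates give $\|v\|_{C^{1,1/2}}\le C(\|v\|_\infty+\ve\delta)$. Also $\Div(\rho^2n\times\nabla n)=0$, and $\rho\to0$ at the ends of $\Sigma$. Hence
\begin{equation}\label{eq:noether}
\int_0^\pi\rho^2\,n\times v\,dx=0\qquad\text{for all }y .
\end{equation}
We claim that $\|v\|_\infty\le C\ve\delta$. Otherwise $\ve\delta/\|v\|_\infty\to0$ along a subsequence. Translate in $y$ so that $|v|\ge\frac12\|v\|_\infty$ somewhere on $\{y=0\}$. By Lemma \ref{le:conv} we may assume that $n\to n_0$. Then $v/\|v\|_\infty$ subconverges to a bounded nonzero field $v_*=a\,n_0'+b\,e_3$. Here $a$ is periodic and $b$ is antiperiodic in $x$, and
\[
\Delta a=0,\qquad\Delta b+b=0 .
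\]
By Fourier series, $a$ is constant and $b=b_1\cos x+b_2\sin x$ with constant $b_1,b_2$. As $|\nabla\ln\rho|\le C\ve$, \eqref{eq:noether} gives in the limit
\[
0=\int_0^\pi n_0\times v_*\,dx=\int_0^\pi(a\,e_3-b\,n_0')\,dx .
\]
So $a=b=0$, a contradiction. The claim is proved.

It follows from \eqref{eq:sys} that $n_{xx}+|n_x|^2n=O(\ve\delta)$. Taking the scalar product with $n_x$ shows that $|n_x|^2=\overline{|n_x|^2}+O(\ve\delta)$. Multiplying by $e^{-ix}$ and integrating then gives
\[
\big(\overline{|n_x|^2}-1\big)\int_0^\pi ne^{-ix}dx=O(\ve\delta).
\]
The last integral stays away from zero, uniformly in $y$, by Lemma \ref{le:conv}. Therefore
\begin{equation}\label{eq:speed}
|\nabla n|^2=1+O(\ve\delta).
\end{equation}

\step{Step 2: The position of the rays.}
Let $f=\rho^2(|\nabla\phi|^2+|\nabla n|^2)$. By Lemma \ref{le:bal} and conformal invariance, $\int_\Sigma f=4\pi\Lambda/\ve$ and $\int_\Sigma f\omega_1=0$. The function $f$ is bounded, and $f-\bar f=O(\delta)$ by \eqref{eq:speed}. Moreover $\omega_1-\eta=(\cos2x+O(\eta))/\cosh2y$. Hence
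\[
\frac{4\pi\Lambda}\ve|\eta|=\Big|\int_\Sigma f\,(\omega_1-\eta)\Big|\le C(\delta+|\eta|),
\]
and so $|\eta|\le C\ve\delta$.

\step{Step 3: The modulus.}
Put $\delta'=(\ve+\delta)\delta$. We subtract the equation $\phi_0''=\ve(1-\phi_0'^2)-\Lambda_0\Gamma_0$ from \eqref{eq:sys} and use Steps 1 and 2. This gives
\begin{equation}\label{eq:xi}
\Delta\xi+2\ve\phi_0'\,\xi_y=(\Lambda_0-\Lambda)\Gamma_0+O(\delta')\,(\ve+\Gamma_0).
\end{equation}
Let $\gamma=e^{2\ve\phi_0}=(\cosh2y)^{-\ve}$. After averaging in $x$ and multiplying by $\gamma$, the left-hand side becomes $(\gamma\bar\xi')'$. The function $\gamma\bar\xi'$ vanishes at $\pm\infty$, and
\[
\int_{|y|}^\infty\gamma\,(\ve+\Gamma_0)\le C\gamma(y).
\]
Integration over $\R$ gives $\Lambda-\Lambda_0=O(\delta')$. Integration from $y$ to the nearer end then gives $\bar\xi'=O(\delta')$. By \eqref{eq:xi} we also have $\Delta\xi=O(\delta')$.

Now \eqref{eq:ell} yields $\delta\le C(\ve+\delta)\delta$. Since $\ve+\delta\to0$, eventually $\delta=0$. Then $\phi-\phi_0$ is constant, $\eta=0$, $n$ is trivial, and $\Lambda=\Lambda_0$, which means $\alpha=\ve/2$. So the cone is a disclination. \qed

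\subsection{Conclusion of the proof of Theorem \ref{th:2}}
Choose $\ve_0\le1/4$ so small that Propositions \ref{pr:freq} and \ref{pr:line} apply. For $\ve\le\ve_0$ we have $\beta<\ve/2$. By Propositions \ref{pr:point} and \ref{pr:line}, every cone is a hedgehog or a disclination.

Let $u$ be a nonconstant minimizer in $\R^3$. By Proposition \ref{pr:freq}, $u_{0,r}$ converges to a cone along a sequence $r\to\infty$. It suffices to find a zero $a$ with $N(a,0^+)\ge N_\infty$, for then $u$ is homogeneous about $a$.

If the limit is a hedgehog, the director is not null-homotopic on a large sphere. So $u$ has a zero $a$, and $N(a,0^+)\ge\beta=N_\infty$.

If the limit is a disclination, $u$ is non-orientable along some loop in $\R^3\setminus Z$. The complement of a closed discrete set is simply connected, so there are zeros $a_j\to a$ with $a_j\ne a$. A limit of $u_{a,|a_j-a|}$ vanishes somewhere on $S^2$, and is thus a disclination. Hence $N(a,0^+)=\ve/2=N_\infty$.

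For the converse, see the Appendix. \qed

\section{Proof of Theorem \ref{th:3}}\label{s:3}
Fix $\ve$. We claim that for every $\delta>0$ there is $c_\delta>0$ with the following property. If $a\in Z$ and $r\le c_\delta d(a)$, then $u_{a,r}$ is within $\delta$ of a cone in $C^0(\overline B_2)$, and $N(a,r)$ is within $\delta$ of the degree of that cone.

Indeed, take any sequence of minimizers, zeros and radii with $r/d(a)\to0$. The frequency is bounded by Lemma \ref{le:freq1} or Proposition \ref{pr:freq}. So the rescalings subconverge to a normalized minimizer in $\R^3$ that vanishes at $0$. By Theorem \ref{th:1} or \ref{th:2}, the limit is a hedgehog centered at $0$ or a disclination with axis through $0$. This proves the claim.

Let $\delta$ be small. Since $N(a,\cdot)$ is continuous, the type of the approximating cone is the same for all $r\le c_\delta d(a)$. This defines $Z_0$ and $Z_1$. If $a\in Z_0$, then $u_{a,r}$ has no zero on $S^2$ for any such $r$, which proves (i).

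Now let $a\in Z_1$. By (i), all zeros within a fixed small multiple of $d(a)$ from $a$ belong to $Z_1$. Let $b$ be one of them and let $r\le c_\delta d(b)$. The zeros of $u_{b,r}$ in $B_2$ lie close to the axis of a disclination. Conversely, $u_{b,r}$ is non-orientable along small circles around that axis, so each disc that they bound contains a zero. Thus $Z\cap B_r(b)$ is within Hausdorff distance $\delta'r$ of a diameter, where $\delta'\to0$ as $\delta\to0$.

Reifenberg's theorem \cite{R} states that, if $\delta'$ is below an absolute constant, a closed set with this property coincides in a ball of comparable size with a bi-H\"older image of an interval. This gives (ii). The bound on the number of components follows by covering $\mathcal K$ with balls. \qed

\section{Proof of Proposition \ref{pr:five}}\label{s:five}
The map $P$ with components $P_i=x_i(x_i^2-\frac35|x|^2)$ is harmonic and vanishes only at $0$. The direction $e_1$ has five preimages on $S^2$, namely
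\[
e_1,\qquad\big(-\sqrt{2/5},\pm\sqrt{3/5},0\big),\qquad\big(-\sqrt{2/5},0,\pm\sqrt{3/5}\big).
\]
At each of them $\det\nabla P>0$, so $P$ has degree $5$.

Let $t=\ve^{-2}-1$. A map $u=|x|^\alpha v(x/|x|)$, with $v$ nowhere zero, solves the Euler--Lagrange equation if
\[
\Delta v+\lambda v+t\,(\Delta|v|+\lambda|v|)\frac v{|v|}=0\ \text{ on }S^2,\qquad\lambda=\alpha(\alpha+1).
\]
We look for $v\in C^{2,1/2}$ that is equivariant under signed permutations of the coordinates and satisfies $\int_{S^2}(v-P)\cdot P=0$. At $t=0$, a solution is $(v,\lambda)=(P,12)$. The only equivariant harmonic cubic maps are the multiples of $P$. Hence the linearization $(\dot v,\dot\lambda)\mapsto\Delta\dot v+12\dot v+\dot\lambda P$ is invertible. The implicit function theorem gives, for small $t$, a solution $u$ of degree $5$ with $|\nabla u|\le C|u|/|x|$.

The function $F(y,p)=\sum_i(y\cdot p_i)^2/|y|^2$, extended by zero at $y=0$, satisfies for $y\ne0$
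\[
\big|F(y+y',p+p')-F(y,p)-DF(y,p)(y',p')\big|\le C\Big(|p'|^2+\frac{|p|^2|y'|^2}{|y|^2}\Big).
\]
This follows from Taylor's formula if $|y'|\le|y|/2$, and from $0\le F(y,p)\le|p|^2$ otherwise. The first variation of $E_\ve$ at $u$ vanishes, also across the origin, since a point has zero capacity. So for compactly supported $\varphi\in H^1$,
\[
E_\ve(u+\varphi)-E_\ve(u)\ge\int|\nabla\varphi|^2-Ct\int\Big(|\nabla\varphi|^2+\frac{|\varphi|^2}{|x|^2}\Big).
\]
For small $t$ this is nonnegative, by the classical Hardy inequality. \qed

\section{Appendix -- minimality of the explicit solutions}
The minimality of $V$ is known; see \cite{HL,AHL}. For $U$ we use the null Lagrangian argument of Lin \cite{L87}, which applies to line fields as well. Let
\[
\mathcal N(u)=(\Div u)^2-\tr\big((\nabla u)^2\big)=\Div\big(u\Div u-(u\cdot\nabla)u\big).
\]
Both expressions are even in $u$. For Lipschitz line fields the identity holds in the sense of distributions, by a cutoff near the zeros. It extends to $H^1$ line fields by Lipschitz approximation \cite{DS}. So $\int\mathcal N(u)$ is unchanged by compactly supported modifications.

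With $b=n\Div n-(n\cdot\nabla)n$ we have
\[
\mathcal N(u)=\rho^2\mathcal N(n)+2\rho\nabla\rho\cdot b,\qquad\mathcal N(n)\le|\nabla n|^2,\qquad|b|^2\le2|\nabla n|^2 .
\]
Therefore
\[
\frac\beta2\,\mathcal N(u)\le|\nabla\rho|^2+\frac{\beta+\beta^2}2\,\rho^2|\nabla n|^2=e(u),
\]
with equality for $u=U$. So $U$ is a minimizer in both classes, for every $\ve$.

Similarly, the identity $|\nabla u|^2=(\Div u)^2+|\operatorname{curl}u|^2-\mathcal N(u)$ shows that line fields with zero divergence and curl minimize $E_1$.

\begin{thebibliography}{99}
\bibitem{AL} F. Almgren and E. Lieb, Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds, Ann. of Math. 128 (1988), 483--530.
\bibitem{A} O. Alper, Rectifiability of line defects in liquid crystals with variable degree of orientation, Arch. Ration. Mech. Anal. 228 (2018); arXiv:1706.02734.
\bibitem{AHL} O. Alper, R. Hardt and F.-H. Lin, Defects of liquid crystals with variable degree of orientation, Calc. Var. Partial Differential Equations 56 (2017); arXiv:1610.06592.
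\bibitem{BCL} H. Brezis, J.-M. Coron and E. Lieb, Harmonic maps with defects, Comm. Math. Phys. 107 (1986), 649--705.
\bibitem{C} G. Canevari, Line defects in the small elastic constant limit of a three-dimensional Landau--de Gennes model, Arch. Ration. Mech. Anal. 223 (2017); arXiv:1501.05236.
\bibitem{DS} C. De Lellis and E. Spadaro, $Q$-valued functions revisited, Mem. Amer. Math. Soc. 211 (2011).
\bibitem{E} J. L. Ericksen, Liquid crystals with variable degree of orientation, Arch. Ration. Mech. Anal. 113 (1991), 97--120.
\bibitem{GS} D. Golovaty and I. Shafrir, A variational singular perturbation problem motivated by Ericksen's model for nematic liquid crystals, arXiv:1910.04626.
\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, Stable defects of minimizers of constrained variational principles, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 297--322.
\bibitem{HL} R. Hardt and F.-H. Lin, Harmonic maps into round cones and singularities of nematic liquid crystals, Math. Z. 213 (1993), 575--593.
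\bibitem{HKS} L. Hauswirth, M. Kilian and M. U. Schmidt, Finite type minimal annuli in $\mathbb S^2\times\R$, arXiv:1210.5606.
\bibitem{H} N. Hitchin, Harmonic maps from a 2-torus to the 3-sphere, J. Differential Geom. 31 (1990), 627--710.
\bibitem{L87} F.-H. Lin, A remark on the map $x/|x|$, C. R. Acad. Sci. Paris S\'er. I Math. 305 (1987), 529--531.
\bibitem{L89} F.-H. Lin, Nonlinear theory of defects in nematic liquid crystals; phase transition and flow phenomena, Comm. Pure Appl. Math. 42 (1989), 789--814.
\bibitem{L91} F.-H. Lin, On nematic liquid crystals with variable degree of orientation, Comm. Pure Appl. Math. 44 (1991), 453--468.
\bibitem{Lu} S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, Indiana Univ. Math. J. 37 (1988), 349--367.
\bibitem{R} E. R. Reifenberg, Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type, Acta Math. 104 (1960), 1--92.
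\bibitem{SU} R. Schoen and K. Uhlenbeck, A regularity theory for harmonic maps, J. Differential Geom. 17 (1982), 307--335.
\bibitem{SW} I. Sterling and H. Wente, Existence and classification of constant mean curvature multibubbletons of finite and infinite type, Indiana Univ. Math. J. 42 (1993), 1239--1266.
\bibitem{TW} C. H. Taubes and Y. Wu, Examples of singularity models for $\mathbb Z/2$ harmonic 1-forms and spinors in dimension 3, arXiv:2001.00227.
\bibitem{U} K. Uhlenbeck, Harmonic maps into Lie groups (classical solutions of the chiral model), J. Differential Geom. 30 (1989), 1--50.
\end{thebibliography}
\end{document}
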